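# Estimating the Covariance of a Convex Body with Subcubically Many Membership Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bringing a convex body in $\mathbb R^d$ into isotropic position requires an estimate of its centroid and an estimate of its covariance matrix. The combined task was recently shown to need $d^3$ membership queries, up to logarithmic factors, and no better bound was known for the covariance alone. We show that the covariance of an arbitrary convex body can be estimated to any fixed relative spectral error with $\widetilde O(d^{23/8})$ membership queries. Neither smoothness, nor prior rounding, nor a warm start is assumed. Hence origin-symmetric bodies can be rounded with subcubically many queries, and the covariance of a convex body is polynomially cheaper to estimate than its mean.

## 1 Introduction

Random walks in a convex body are most efficient when the body has comparable variance in all directions. Algorithms for sampling and volume computation therefore usually start by searching for an affine change of coordinates with this property. Here we study how many queries the linear part of this transformation requires.

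We work in the following setting. A convex body $K\subset\mathbb R^d$ satisfies $\mathbb B\subseteq K\subseteq R\mathbb B$, where $\mathbb B$ is the Euclidean unit ball and $R$ is known. We may ask whether any given point lies in $K$, and only these queries are counted. Let $\nu$ be the uniform distribution on $K$ and $\Sigma$ its covariance matrix. Given $\varepsilon\in(0,1/2)$, we want a matrix $\widehat\Sigma$ with
$$(1-\varepsilon)\Sigma\preceq\widehat\Sigma\preceq(1+\varepsilon)\Sigma. \tag{1}$$

The standard estimator is the empirical covariance. It needs at least $d$ samples, and the usual walks spend about $d^2$ queries on each, even in a body that is already isotropic. Liu, Peng, Stepin and Tang (2026) attained the resulting cubic bound for all bodies. They also proved a matching lower bound for *rounding*, which asks for an affine image of $\nu$ with covariance between $I/2$ and $2I$ and mean of norm at most $1/2$. Their hard instances hide information in the centroid. This leaves open whether (1), or the rounding of symmetric bodies, also has cubic complexity.

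In this paper we show that it does not: $\widetilde O(d^{23/8})$ queries suffice. Our method first computes a matrix that is accurate in all but about $d^{7/8}$ directions, using curvature information about a smoothed version of $K$. It then finds and repairs the remaining directions at a cost of about $d^2$ queries each.

Section 2 reduces the problem to Gaussians restricted to a convex body, and Section 3 presents the two stages of the estimator for these. The main theorem is stated in Section 4, followed by some remarks in Section 5. Earlier work is discussed in Appendix A, and Appendices B to F contain the proofs.

## 2 Learning the Transformation

### 2.1 Notation

We write $Z$ for a standard Gaussian vector independent of everything else, $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, and $\|\cdot\|_K$ for the gauge of $K$. The letters $c,C$ denote positive universal constants. We assume that $d$ exceeds a universal constant, since otherwise known algorithms suffice.

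The notation $\widetilde O$ hides factors polynomial in $\log(dR)$ and $1/\varepsilon$. The accuracy and failure parameters $\alpha,\beta,\delta$ always have reciprocals of size $\widetilde O(1)$. We fix $N=(dR/\varepsilon)^{C_0}$ with a large constant $C_0$ and call a body *admissible* if it lies between $N^{-1}\mathbb B$ and $N\mathbb B$.

### 2.2 Gaussian Windows

**Definition 2.1.** The *window* of a body $K$ at $y\in\mathbb R^d$ is the distribution $\nu_y$ obtained by conditioning $\mathcal N(y,I)$ on $K$. We denote its mean by $m(y)$ and its covariance by $A(y)$.

If $X$ is uniform on $K$, then $\nu_y$ is the law of $X$ given $X+Z=y$. The Brascamp–Lieb inequality gives $0\preceq A(y)\preceq I$. Thus a few windows suffice to estimate $\mathbb EA(X+Z)$, provided that each $A(y)$ can be computed.

Algorithm 1 uses this average to update a linear transformation. In it, $c_P=C\log d$ is an upper bound on the Poincaré constants of isotropic log-concave measures (Klartag, 2023).

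> **Algorithm 1.** Set $\omega=4c_P/\varepsilon$, $\alpha=\varepsilon/(4\omega)$ and $\Sigma_0=(d+1)^{-2}I$.
>
> 1. Let $x_0$ be the average of $\lceil C\log^4d\rceil$ samples from $\nu$.
> 2. For $i=0,1,\dots,\lceil C\log(dR)\rceil$:
>    - Set $W=(\omega\Sigma_i)^{1/2}$ and $K_i=W^{-1}(K-x_0)$.
>    - Draw $\widetilde O(1)$ independent points $y=W^{-1}(X-x_0)+Z$ with $X\sim\nu$.
>    - For each of them compute a symmetric matrix within $\alpha/2$, in operator norm, of the window covariance $A(y)$ of $K_i$. Let $\widehat A$ be the average.
>    - Set $\Sigma_{i+1}=W(\widehat A+\alpha I)W$.
> 3. Return the last $\Sigma_{i+1}$.

## 3 Estimating the Covariance of a Window

### 3.1 Windows as Projections

We first represent $\nu_y$ as a Lipschitz function of $y$ and Gaussian noise. The construction is a finite-dimensional version of the dimensional reduction of Parisi and Sourlas (1979).

Let $\ell=\lceil\log^2N\rceil$, $\mathbb T=\mathbb R^2/\ell\mathbb Z^2$ and $\Omega=\{2\pi k/\ell:k\in\mathbb Z^2,\ |k|_\infty\le\ell^2\}$. Let $\mathcal H$ be the space of trigonometric polynomials $\phi:\mathbb T\to\mathbb R^d$ of the form
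$$\phi(z)=\sum_{p\in\Omega}\hat\phi(p)e^{ip\cdot z},\qquad\text{with norm}\qquad \|\phi\|_{\mathcal H}^2=\frac{\ell^2}{2\pi}\sum_{p\in\Omega}e^{|p|^2/2}|\hat\phi(p)|^2 .$$
We identify vectors with constant functions and write $\bar\phi=\hat\phi(0)$.

Let $\mathcal C\subset\mathcal H$ consist of those $\phi$ that take values in $K$ on the regular $n\times n$ grid of $\mathbb T$, and let $\Pi$ be the metric projection onto $\mathcal C$. For a standard Gaussian vector $\xi$ of $\mathcal H$, put
$$\phi_y=\Pi(y+\xi).$$

**Lemma 3.1.** *Let $K$ be admissible, $|y|\le2N$ and $n=\lceil C\sqrt d\,\ell^4/\delta\rceil$.*

*(a) If $h$ is smooth with bounded derivatives, $|\nabla h|\le1$ and $\|\nabla^2h\|\le1$, then $|\mathbb Eh(\phi_y(0))-\nu_y(h)|\le\delta$.*

*(b) We have $|\mathbb E\bar\phi_y-m(y)|\le\delta$.*

*(c) With $\widetilde O(d^2)$ queries one can compute $\phi_y$, with error and failure probability at most $e^{-\log^4N}$.*

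**Corollary 3.2.** *A point whose law is within total variation distance $\delta$ of $\nu$ can be generated with $\widetilde O(d^2)$ queries.*

*Proofs.* See Appendix B. ∎

### 3.2 A Coarse Estimate

Let $f$ be convex, and denote by $\mathbb E\nabla^2f(Z)$ the Hessian of $x\mapsto\mathbb Ef(x+Z)$ at zero. Averaging $\nabla f(Z)Z^\top$ estimates this matrix to constant Frobenius error with about $d$ gradients. The next lemma needs the equivalent of only $\sqrt d$ gradients, although $f$ may be nonsmooth.

**Lemma 3.3.** *Let $f:\mathbb R^d\to\mathbb R$ be convex and $3$-Lipschitz, with $|f(0)|\le N^{O(1)}$ and $\mathbb Ef(tZ)\le f(0)+t$ for all $t\ge0$. With an expected number $\widetilde O(d^{3/2})$ of queries of the form "is $f(x)\le a$?", one can generate a matrix $\widehat D$ such that*
$$\|\mathbb E\widehat D-\mathbb E\nabla^2f(Z)\|_F\le Cd^{-3},\qquad \mathbb E\|\widehat D\|_F^2=\widetilde O(1).$$

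*Proof.* See Appendix C. ∎

Multiplying such estimates along the leaves of a branching process gives an approximation to $A(y)$ of the following kind.

**Definition 3.4.** A symmetric matrix $M$ is an *$(\alpha,k)$-estimate* of $A$ if $A-M=E_1+E_2$ with symmetric matrices satisfying $\|E_1\|\le\alpha$ and $\|E_2\|_F^2\le k$.

**Proposition 3.5.** *Let $K$ be admissible with $\mathbb E\|Z\|_K\le w$ for a known $1\le w=\widetilde O(1)$. Given $Y=X+Z$ with $X$ uniform on $K$, one can compute an $(\alpha,k)$-estimate of $A(Y)$ with $k=\widetilde O(d^{7/8})$ using $\widetilde O(d^{23/8})$ queries. The failure probability, over $Y$ and the algorithm, is at most $\beta$.*

*Proof.* See Appendix D. ∎

### 3.3 Correcting the Remaining Directions

Since $A=\nabla m$, Lemma 3.1 provides products of $A(y)$ with vectors, by finite differences with common noise. The variance of these products does not grow with $d$, so a power iteration can locate the errors of a coarse estimate.

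**Proposition 3.6.** *Let $K$ be admissible, $|y|\le N$ and $1\le k\le N$. From an $(\alpha,k)$-estimate of $A(y)$ one can compute, with $\widetilde O(kd^2)$ queries, a symmetric matrix $M$ such that $\|A(y)-M\|\le21\alpha$ with probability at least $1-\beta$.*

*Proof.* See Appendix E. ∎

## 4 Query Complexity

We run Algorithm 1 with the sampler of Corollary 3.2. Each window covariance is computed by Proposition 3.5 followed by Proposition 3.6.

**Theorem 4.1.** *For every convex body $\mathbb B\subseteq K\subseteq R\mathbb B$ in $\mathbb R^d$ and every $\varepsilon\in(0,1/2)$, this algorithm returns a matrix satisfying (1) with probability at least $9/10$. It uses at most*
$$d^{23/8}\,\big(\varepsilon^{-1}\log(dR)\big)^{C}$$
*membership queries.*

*Proof.* See Appendix F. ∎

Taking $\varepsilon=1/4$ and applying $\widehat\Sigma^{-1/2}$ gives the following.

**Corollary 4.2.** *A convex body with known centroid, in particular one with $K=-K$, can be rounded with $\widetilde O(d^{23/8})$ membership queries.*

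For general bodies with $R=d^{O(1)}$, rounding requires $\Omega(d^3/\log^2d)$ queries (Liu et al., 2026). By Theorem 4.1, the centering alone is responsible for this cubic cost.

## 5 Concluding Remarks

We have shown that the covariance of every convex body can be learned with polynomially fewer than $d^3$ membership queries. We do not expect the exponent $23/8$ to be optimal. It balances the costs $d^{5/2}\eta^{-3}$ and $d^3\eta$ of the two stages at the smoothing scale $\eta=d^{-1/8}$. The only lower bound we know is the $\Omega(d^2)$ obtained by counting ellipsoids.

Two limitations should be noted. The dependence on $1/\varepsilon$ is a polynomial that we have not optimized. Moreover, Lemma 3.3 probes the body at resolution $2^{-O(\sqrt d)}$, so the theorem does not cover weak oracles of only polynomial precision.

## Appendix A: Connections to Other Works

Rounding by empirical covariances goes back to Kannan, Lovász and Simonovits (1997). Its cost was reduced to $\widetilde O(d^4)$ by Lovász and Vempala (2006), to $\widetilde O(d^{7/2})$ by Jia, Laddha, Lee and Vempala (2026), and to $\widetilde O(d^3)$ by Liu et al. (2026). Algorithm 1 shares with these works the alternation between estimating a covariance and changing coordinates.

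The dimensional reduction of Parisi and Sourlas (1979) was made rigorous, in other settings, by Klein, Landau and Perez (1984) and by Albeverio, De Vecchi and Gubinelli (2020). We need a quantitative version with hard constraints and prove it directly. The decay estimate in that proof follows Combes and Thomas (1973). Sampling by randomly perturbed optimization is known as perturb-and-MAP (Papandreou and Yuille, 2011).

Appendix D applies the branching representation of McKean (1975) to the covariance equation of stochastic localization (Eldan, 2013). The random choice of scale in Appendix C is in the spirit of quantitative differentiation (Cheeger, 2012). Removing a learned subspace before Monte Carlo estimation is the idea behind Hutch++ (Meyer, Musco, Musco and Woodruff, 2021). Power iteration with noise was studied by Hardt and Price (2014).

Besides textbook inequalities and Klartag's bound, we use the following results.

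**(R1)** *(Lee, Sidford and Vempala, 2018; Lee, Sidford and Wong, 2015.)* For a convex body in dimension $D$ with known inner and outer balls, approximate separation takes $D$ membership queries, and minimizing a known convex function takes $D$ separation queries. Both bounds hold up to polylogarithmic factors in the dimension, the ratio of the radii, the inverse accuracy and the inverse failure probability.

**(R2)** *(Mackey and Gorham, 2016, Theorem 2.1.)* Let $V$ be smooth and convex with third and fourth derivatives bounded by $\kappa\ge1$, let $\mu\propto e^{-V-|x|^2/2}$, and let $h$ be as in Lemma 3.1(a). Then $h-\mu(h)=F\cdot(x+\nabla V)-\operatorname{div}F$ for a $C^1$ vector field $F$ with $|F|\le C$ and $\|\nabla F\|\le C\kappa$.

**(R3)** *(Gopi, Lee and Liu, 2022.)* Let $U$ be an expectation of $G$-Lipschitz convex functions and $1\le t\le G^2$. One can sample from the density proportional to $e^{-U(x)-t|x-y|^2/2}$ with total variation error $\tau$, using an expected number $(G^2/t)\operatorname{polylog}(dG/\tau)$ of values of these functions. The values enter only through comparisons of polynomials in them with uniform random numbers, so they may be supplied by bisection.

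**(R4)** *(Bizeul and Klartag, 2025; the upper bound is due to Eldan and Lehec, 2014.)* For isotropic log-concave $X$ and any gauge $\|\cdot\|_K$,
$$(C\log d)^{-1}\,\mathbb E\|Z\|_K\le\mathbb E\|X\|_K\le C\log d\;\mathbb E\|Z\|_K.$$

## Appendix B: Proofs for Section 3.1

Call a quantity *negligible* if it is at most $N^{O(1)}e^{-c\log^{3/2}N}$, and write $\approx$ for equality up to such a quantity. Put
$$G(z)=\ell^{-2}\sum_{p\in\Omega}e^{-|p|^2/2+ip\cdot z},\qquad g(z)=\frac{e^{-|z|^2/2}}{2\pi}.$$
By Poisson summation, $G$ differs negligibly in $C^1$ from the periodization of $g$. The reproducing kernel of $\mathcal H$ is $2\pi G$, so $|\phi(z)|\le2\|\phi\|_{\mathcal H}$.

### B.1 Smooth Potentials

Let $V$ be smooth and convex, with derivatives of orders one to four bounded by some $1\le\kappa\le N^{O(1)}$. Let $\phi$ minimize
$$\tfrac12\|\phi-y-\xi\|_{\mathcal H}^2+\frac1{2\pi}\int_{\mathbb T}V(\phi(z))\,dz. \tag{2}$$

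**Lemma B.1.** *For $h$ as in Lemma 3.1(a) and $\mu\propto e^{-V(x)-|x-y|^2/2}$, we have $\mathbb Eh(\phi(0))\approx\mu(h)$.*

*Proof.* After translating $V$ we may assume $y=0$. The optimality condition reads $\phi=\xi-G*\nabla V(\phi)$. With $H(z)=\nabla^2V(\phi(z))$, the derivative of $\phi$ with respect to $\xi$ is the inverse $\mathcal R$ of $\chi\mapsto\chi+G*(H\chi)$. It is a self-adjoint contraction of $\mathcal H$.

For $v\in\mathbb R^d$ let $\psi_{z,v}=\mathcal R[G(\cdot-z)v]$. Then $|\psi_{z,v}|\le|v|$, the gradient of $v\cdot\phi(z)$ with respect to $\xi$ is $2\pi\psi_{z,v}$, and
$$\psi_{z,v}=G*\lambda_{z,v},\qquad\text{where}\quad\lambda_{z,v}=v\,\delta_z-H\psi_{z,v}\,dw. \tag{3}$$

*Step 1: decay.* Let $|v|=1$. We claim that $\psi=\psi_{z,v}$ is negligible at every point whose sup-distance from $z$ on $\mathbb T$ is at least $\ell/8$.

Take such a point as the origin, lift all functions to the plane, and let $Q=[-\ell/16,\ell/16]^2$. On $L^2(Q)$ define $\mathcal T\chi=\chi+g*(\mathbf 1_QH\chi)$. By (3), the function $r=\mathcal T\psi$ is bounded by $N^{O(1)}$ on $Q$ and negligible on $Q/2$.

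Let $|a|\le a_0:=(2\log4\kappa)^{-1/2}$ and $\|\chi\|_a=\|e^{a\cdot w}\chi\|_{L^2(Q)}$. The Fourier transform of $e^{a\cdot w}g(w)$ has real part
$$e^{(|a|^2-|p|^2)/2}\cos(a\cdot p)\ge-\frac1{2\kappa},$$
because the cosine is negative only if $|p|\ge1/a_0$. Pair $\mathcal T\chi$ with $e^{2a\cdot w}H\chi$ and use $\chi\cdot H\chi\ge|H\chi|^2/\kappa$. This gives
$$\|H\chi\|_a\le2\kappa\|\mathcal T\chi\|_a. \tag{4}$$
In particular $\mathcal T$ is injective. Being a compact perturbation of the identity, it is invertible.

Split $r$ into its restriction to $Q/2$ and four pieces, each supported in one of the half-planes $\{\pm w_k\ge\ell/32\}$. Every piece $r_j$ has negligible norm $\|r_j\|_a$ for a suitable $a\in\{0,\mp a_0e_k\}$. By (4) and Cauchy–Schwarz, $g*(\mathbf 1_QH\mathcal T^{-1}r_j)(0)$ is negligible. Summing over $j$ gives $\psi(0)\approx r(0)\approx0$.

*Step 2: a differential identity.* Let $F$ be the vector field from (R2). Put $X=\phi(0)$, $v_i=\nabla F_i(X)$ and
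$$u(z)=\mathbb E\big[F(X)\cdot\nabla V(\phi(z))\big],\qquad b(z)=\sum_{i=1}^d\mathbb E\big[e_i\cdot H(z)\psi_{0,v_i}(z)\big].$$
The map $\xi\mapsto\phi$ commutes with translations of $\mathbb T$. Hence the derivative in $z_k$ of a function $\Theta$ of $\phi(z)$ equals $\langle\nabla_\xi\Theta,\partial_k\xi\rangle_{\mathcal H}$.

We now integrate by parts in $\xi$. The operator $\partial_k$ is antisymmetric on $\mathcal H$, so the term containing $\nabla_\xi^2\Theta$ vanishes. With $v_i'=H(z)e_i$, what remains is
$$\partial_ku(z)=(2\pi)^2\sum_i\mathbb E\langle\partial_k\psi_{0,v_i},\psi_{z,v_i'}\rangle_{\mathcal H}=2\pi\sum_i\mathbb E\iint\partial_kG(w'-w)\,d\lambda_{0,v_i}(w)\cdot d\lambda_{z,v_i'}(w').$$

Let $|z|\le\ell/8$ and use coordinates in $[-\ell/2,\ell/2)^2$. By Step 1, both measures have negligible mass outside $[-\ell/4,\ell/4]^2$. We may therefore replace $\partial_kG(w'-w)$ by $-(w_k'-w_k)G(w'-w)$. By (3), the double integral becomes
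$$-\int w_k\,\psi_{0,v_i}\cdot d\lambda_{z,v_i'}+\int w_k\,\psi_{z,v_i'}\cdot d\lambda_{0,v_i}=-z_k\,v_i'\cdot\psi_{0,v_i}(z),$$
since the two terms containing $H(w)$ cancel. Thus $\nabla u(z)\approx-2\pi b(z)\,z$ for $|z|\le\ell/8$.

*Step 3: Stein's identity.* Let $\bar u(t)$ and $\bar b(t)$ be the averages of $u$ and $b$ over the circle $|z|=t$. As $u$, $\nabla u$ and $b$ are bounded by $N^{O(1)}$,
$$u(0)-\int_{\mathbb T}Gu\approx-\int_0^\infty e^{-t^2/2}\,\bar u'(t)\,dt\approx2\pi\int_0^\infty te^{-t^2/2}\,\bar b(t)\,dt\approx2\pi\int_{\mathbb T}Gb.$$
By the optimality condition, the left side equals $\mathbb E[F(X)\cdot(\nabla V(X)+X-\xi(0))]$. By (3) and Gaussian integration by parts, the right side equals
$$2\pi\sum_i\mathbb E\big[e_i\cdot(G(0)v_i-\psi_{0,v_i}(0))\big]=2\pi G(0)\,\mathbb E\operatorname{div}F(X)-\mathbb E[F(X)\cdot\xi(0)].$$
Since $2\pi G(0)\approx1$, the lemma follows from (R2). ∎

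### B.2 Proof of Lemma 3.1

Let $\rho=N^{-C}$ with $C$ large. Let $V$ be the convolution of $\rho^{-2}(\operatorname{dist}(\cdot,K)-\rho)_+$ with an even product mollifier supported in $\rho\mathbb B$. Then Lemma B.1 applies, $V$ vanishes on $K$, and $\operatorname{dist}(\cdot,K)\le\rho+\rho^2V$.

*Comparison of the measures.* For $s\ge0$, convexity gives $|(1+s)x-y|^2\ge|x-y|^2-s|y|^2$. So the $\mathcal N(y,I)$-measure of $(1+s)K$ exceeds that of $K$ by a factor of at most $e^{s(d+|y|^2/2)}$. Outside $(1+s)K$ we have $V\ge\rho^{-2}(s/N-\rho)$. Hence
$$\int_{K^c}(1+|x|)\,d\mu\le\rho N^{O(1)},$$
with an exponent that does not depend on $\rho$. As $\mu$ conditioned on $K$ is $\nu_y$, we obtain $|\mu(h)-\nu_y(h)|\le\delta/4$.

*Comparison of the minimizers.* Put $\mathcal E(\chi)=\frac12\|\chi-y-\xi\|_{\mathcal H}^2$. The minimizer $\phi$ of (2) and the projection $\phi_y$ are images of $y+\xi$ under nonexpansive maps. Both maps fix $0$ and, by Jensen's inequality, send constants to constants. Thus $\phi$ and $\phi_y$ have norm at most $\|y+\xi\|_{\mathcal H}$, and their nonconstant parts have norm at most $\|\xi\|_{\mathcal H}$.

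Let $J$ be a product of two Jackson kernels of degree at most $n/2$. It is an even probability density on $\mathbb T$, bounded by $Cn^2$, with second moment at most $C\ell^2/n^2$. Its Fourier multipliers on $\Omega$ therefore lie in $[1-\theta,1]$, where $\theta=C\ell^4/n^2$. For $\chi\in\{\phi,\phi_y\}$ it follows that
$$\|J*\chi-\chi\|_{\mathcal H}\le\theta\|\xi\|_{\mathcal H},\qquad\mathcal E(J*\chi)\le\mathcal E(\chi)+3\theta\|\xi\|_{\mathcal H}^2. \tag{5}$$

The grid integrates $J(z-\cdot)\chi$ exactly, so $J*\chi(z)$ is a convex combination of the grid values of $\chi$. In particular $J*\phi_y$ takes all its values in $K$ and incurs no penalty in (2). Hence
$$\mathcal E(\phi)\le\mathcal E(J*\phi_y)\le\mathcal E(\phi_y)+3\theta\|\xi\|_{\mathcal H}^2.$$

Conversely, comparing $\phi$ with $0$ in (2) gives $\int V(\phi)\le\pi\|y+\xi\|_{\mathcal H}^2$. So $J*\phi$ stays within distance $e=\rho+C\rho^2n^2\|y+\xi\|_{\mathcal H}^2$ of $K$, and $\phi'=(1+Ne)^{-1}J*\phi$ belongs to $\mathcal C$. The projection satisfies
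$$\tfrac12\|\phi'-\phi_y\|_{\mathcal H}^2\le\mathcal E(\phi')-\mathcal E(\phi_y).$$
Combining these estimates with (5), we get
$$\mathbb E\|\phi-\phi_y\|_{\mathcal H}^2\le C\theta\dim\mathcal H+\rho N^{O(1)}\le\delta^2/16.$$
This proves (a). It also proves (b), because $\mathbb E\bar\phi=\mathbb E\phi(0)$ by translation invariance.

*Cost.* To separate a point of $\mathcal H$ from $\mathcal C$, test its $n^2=\widetilde O(d)$ grid values, slightly shrunk towards $0$, for membership. If a test fails, separate that one value from $K$ by (R1). This takes $\widetilde O(d)$ queries in total. The set $\mathcal C$ has dimension $\widetilde O(d)$ and lies between balls of radii $1/(2N)$ and $Ne^{O(\ell^2)}$. So (R1) gives (c). ∎

### B.3 Proof of Corollary 3.2

Let $X\sim\nu$ and $Y_t=X+B_t/t$ for an independent Brownian motion $B$. Given $Y_t=y$, the law of $\sqrt tX$ is the window of $\sqrt tK$ at $\sqrt t\,y$, and $Y_{2t}=\frac12(y+X+Z/\sqrt t)$.

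Let $\delta'=\delta/(C\log N)$. For a Borel set $S$, the function $h(x)=\mathbb P(x+Z\in S)$ is covered by Lemma 3.1(a). Each doubling of $t$ can therefore be simulated with total variation error $\delta'$. The event $|\sqrt tY_t|>N$ has probability below $\delta'$.

We start at $t=\delta'^2/R^2$, where $Y_t$ is within $\delta'$ of $Z/\sqrt t$ in total variation. We stop once $t\ge d^3/\delta'^2$ and return $Y_t$. Its law is within $\delta'$ of $\nu$, since $(1-|u|)K+u\subseteq K$ for $|u|\le1$ shows that a shift by $u$ changes $\nu$ by at most $d|u|$. There are $O(\log N)$ doublings. ∎

## Appendix C: Proof of Lemma 3.3

Let $L=\lceil\sqrt d\rceil$. Draw $j$ uniformly from $\{L+1,\dots,2L\}$ and set $s=2^{-j}/\sqrt d$. Write $\gamma_s=\mathcal N(0,(1-s^2)I)$, and let $D_s$ be the Hessian of $x\mapsto\mathbb Ef(x+sZ)$. The matrix to be estimated is $D=\int D_s\,d\gamma_s$.

The function $t\mapsto\mathbb Ef(tZ)$ is convex and even, so by assumption it is $1$-Lipschitz. Its derivative at $1$ is $\operatorname{tr}D$, whence $\operatorname{tr}D\le1$. For $x\in\mathbb R^d$ define
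$$\varphi_x(u)=s^{-2}f(x+su),\qquad b_x(u)=\varphi_x(u)+\varphi_x(-u)-2\varphi_x(0).$$

We will sample points $x$ in proportion to the local curvature of $f$. Near such a point, gradient differences typically lie close to a subspace of dimension $L$, which reduces the variance of a regression estimate.

### C.1 The Size of the Curvature

Let $m_i(x)$ be a median of $b_x(2^iZ)$, and put
$$\rho(x)=1+\max_{0\le i\le j}16^{-i}m_i(x).$$
The Lipschitz property above gives $\int\mathbb Eb_x(2^iZ)\,d\gamma_s\le2\cdot4^i$. Hence $\int\rho\,d\gamma_s\le C$.

The set $\{u:b_x(2^iu)\le m_i(x)\}$ is convex and symmetric, with Gaussian measure at least $1/2$. Gaussian concentration for its dilates gives
$$\mathbb P\big(b_x(2Z)>16^i\rho(x)\big)\le Ce^{-c4^i}\qquad(i\le j).$$
For $i>j$ the same bound follows from $b_x(2Z)\le12|Z|/s$. Thus $\|b_x(2Z)\|_{L^p}\le Cp^2\rho(x)$ for all $p\ge1$.

Let $\varphi$ be $\varphi_x$ minus a supporting affine function at $0$. Then $0\le\varphi\le b_x$, so $\nabla\varphi(v)\cdot u\le b_x(v+u)$. Averaging the positive part over a Gaussian $u$ yields
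$$\|\nabla\varphi(Z)\|_{L^p}\le Cp^2\rho(x). \tag{6}$$

Let $B$ be a Brownian motion. For $t\in[0,1)$ put
$$\sigma=\sqrt{1-t},\qquad M_t=D_{\sigma s}(x+sB_t),\qquad\theta_t=\operatorname{tr}M_t,\qquad\bar M_t=M_t/\theta_t,$$
with $0/0=0$. The process $M_t$ is a positive semidefinite martingale, and Itô's formula gives
$$\nabla\varphi(B_1)-\mathbb E\nabla\varphi(B_1)=\int_0^1M_t\,dB_t. \tag{7}$$
We have $\sigma\theta_t=\mathbb E[\nabla\varphi(B_t+\sigma Z)\cdot Z\mid B_t]$, and $B_t+(1+\sigma)Z$ has covariance at most $4I$. Therefore
$$\|\theta_t\|_{L^p}\le Cp^2\rho(x)/\sigma,\qquad\mathbb E\theta_t=\theta_0\le C\rho(x). \tag{8}$$

### C.2 Approximate Linearity at a Random Scale

Define
$$\Delta(x)=\int_0^1\mathbb E\big[\theta_t\|\bar M_t-\bar M_0\|_F^2\big]\frac{dt}\sigma,\qquad\Psi(s)=\int\frac{\|D_s\|_F^2}{\operatorname{tr}D_s}\,d\gamma_s\in[0,1].$$
Expanding the square and using the martingale property gives
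$$\int\mathbb E\big[\theta_t\|\bar M_t-\bar M_0\|_F^2\big]\,d\gamma_s=\Psi(\sigma s)-\Psi(s).$$
So $\Psi$ is nonincreasing, and the sum of these differences over all $j$ is at most $1+\log_2(1/\sigma)$. Consequently
$$\mathbb E_j\int\Delta\,d\gamma_s\le5/L. \tag{9}$$

Fix $x$ and let $\Lambda=C\log^2d$. By (8), $\mathbb P(\theta_t>\Lambda\rho/\sigma)\le d^{-20}$. Set $\tilde\theta_t=\theta_t$ if $\theta_t\le\Lambda\rho/\sigma$ and $\sigma\ge d^{-2}$, and $\tilde\theta_t=0$ otherwise. Write the integral in (7) as $\bar M_0u+e$, where $u=\int_0^1\tilde\theta_t\,dB_t$.

Since $\int\tilde\theta_t^2\,dt\le4\Lambda^2\rho^2\log d$, the coordinates of $u$ in an eigenbasis of $\bar M_0$ are sub-Gaussian. Hence
$$\|u^\top\bar M_0u\|_{L^p}\le p\,\widetilde O(\rho^2). \tag{10}$$
By Hölder's inequality and (8), $\mathbb E[\theta_t^2\mathbf 1_S]\le C\rho^2\sigma^{-3/2}\mathbb P(S)^{1/4}$ for every event $S$. We apply this to $S=\{\tilde\theta_t\ne\theta_t\}$. Itô's isometry then gives
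$$\mathbb E|e|^2\le\Lambda\rho\Delta+C\rho^2/d. \tag{11}$$

### C.3 Sampling the Base Points

Draw $n=\lceil CL\rceil$ standard Gaussian vectors $g_1,\dots,g_n$. Generate one point from $\gamma_s$. Then perform the following trial $12d$ times independently.

1. Pick $g$ uniformly among the $g_l$, and pick $i\in\{0,\dots,j\}$ with probability $4^{-i}/2$. End the trial if no $i$ is picked or $|g|>2\sqrt d$.
2. Draw $z\sim\gamma_s$ and a uniformly shifted grid of spacing $h=2^is$ in $[-d^{-1/2},d^{-1/2})$.
3. Select at most one grid point. The point $\tau$ has probability $s^2b_{z+\tau g}(2^ig)/(12\sqrt d\,h)$. If it is selected, generate $x=z+\tau g$.

The numerators in step 3 are second differences of $\tau\mapsto f(z+\tau g)$. They telescope, so the probabilities sum to at most one.

Let $r(x,g)$ be the density with respect to $\gamma_s$ of $z+\tau g$, where $\tau$ is uniform on the interval. Set $r=0$ if $|g|>2\sqrt d$. Otherwise $r\ge e^{-4}$ by Jensen's inequality. Given $j$ and the $g_l$, the generated points have intensity $q\,d\gamma_s$, where
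$$q(x)=1+\frac1n\sum_{l=1}^n\sum_{i=0}^j16^{-i}\,r(x,g_l)\,b_x(2^ig_l).$$

The derivative of $\tau\mapsto\mathbb Ef(z+\tau Z)$ is at most $2|\tau|$ in absolute value. By telescoping, a trial therefore generates a point with probability at most $1/d$, on average over the $g_l$.

For fixed $x$, take the index $i$ that attains the maximum in $\rho(x)$. With probability $1-e^{-cn}$, at least a quarter of the $g_l$ satisfy $|g_l|\le2\sqrt d$ and $b_x(2^ig_l)\ge m_i(x)$. In that case $q(x)\ge c\rho(x)$. Since $q\ge1$ and $\rho\le2^{O(L)}$, averaging over the $g_l$ gives
$$\mathbb E\int q\,d\gamma_s\le13,\qquad\mathbb E\,\frac1{q(x)}\le\frac C{\rho(x)}. \tag{12}$$

### C.4 The Estimator

At a generated point $x$, write $q=q(x)$. Let $\widetilde\nabla(v)$ be the forward-difference gradient of $\varphi_x$ at $v$ with step $s^5$, computed from values rounded to multiples of $s^5qd^{-4}$.

Before rounding, the error in coordinate $k$ at $v=Z$ lies between $0$ and $\partial_k\varphi_x(Z+s^5e_k)-\partial_k\varphi_x(Z)$. This bound is at most $6/s$ and has mean at most $6s^4$. Thus
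$$\|\widetilde\nabla(Z)-\nabla\varphi_x(Z)\|_{L^4}\le Cqd^{-3}. \tag{13}$$

Let $Y=\widetilde\nabla(Z)-\widetilde\nabla(Z')$ with independent standard Gaussians $Z,Z'$, and let $Y_1,Y_2,\dots$ be independent copies. We can write $Y_l=\bar M_0u_l+e_l$. Here $u_l$ obeys (10), and $e_l$ obeys (11) up to a constant factor and the error (13).

Let $\delta_l$ be the distance of $Y_l$ from the span of its predecessors. Let $a_l$ be the corresponding Gram–Schmidt unit vector, or zero if $\delta_l=0$. Then
$$\delta_l^2=(a_l\cdot Y_l)^2\le2(a_l^\top\bar M_0a_l)(u_l^\top\bar M_0u_l)+2|e_l|^2,\qquad\sum_la_l^\top\bar M_0a_l\le1.$$
The sequence $\mathbb E\delta_l^2$ is nonincreasing, and (10) gives $\mathbb E\max_{l\le L}u_l^\top\bar M_0u_l=\widetilde O(\rho^2)$. Let $P$ be the orthogonal projection onto the span of $Y_1,\dots,Y_L$, and $P^\perp=I-P$. For a fresh $Y$ we conclude that
$$\mathbb E|P^\perp Y|^2\le\widetilde O(\rho^2/L+\rho\Delta)+Cq^2d^{-6}. \tag{14}$$

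Keeping $P$ fixed, let $S_x$ be the average of $L$ fresh copies of
$$Y(PZ)^\top+(PZ)(P^\perp Y)^\top+(P^\perp Y)(P^\perp Z)^\top.$$
We have $\mathbb E[\nabla\varphi_x(Z)Z^\top]=M_0$ and $M_0P+PM_0P^\perp+P^\perp M_0P^\perp=M_0$. By (13), the mean of $S_x$ given $P$ is therefore within $Cqd^{-3}$ of $M_0=D_s(x)$ in Frobenius norm.

To bound the variance, use (6) and $\||PZ|^2\|_{L^2}\le CL$ for the first two terms. For the third, use (14) on the event $|Z|^2\le4d$, and (6) on its exponentially unlikely complement. As $d\le L^2$, we find
$$\mathbb E\|S_x\|_F^2\le\widetilde O(\rho^2+L\rho\Delta)+Cq^2.$$

The output is
$$\widehat D=\sum_xS_x/q(x),$$
summed over the generated points. Given $j$ and the $g_l$, its mean is within $Cd^{-3}\int q\,d\gamma_s$ of $D$, and $\int q\,d\gamma_s\le12d+1$ always holds. Its conditional variance is at most $\int q^{-1}\,\mathbb E\|S_x\|_F^2\,d\gamma_s$, because the trials are independent. Now (9), (12) and $\int\rho\,d\gamma_s\le C$ give both moment bounds of the lemma.

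### C.5 Counting the Queries

After an initial search for $f(0)$, bisection gives a value of $f$ to accuracy $2^{-O(L)}$ with $O(L)$ queries.

By telescoping, $O(1)$ values decide whether a trial selects a point. If it does, $O(L)$ further values locate that point by binary search. These decisions are comparisons with a uniform random number, so they can be made exactly by refining values when necessary. Computing $q(x)$ to relative accuracy $2^{-L}$, which does not affect the bounds above, takes $O(L^2)$ values. The expected cost so far is $O(dL+L^3)$.

It remains to compute $4L$ gradients at each generated point. The first, at a point $Z_0$, costs $O(dL)$ queries. At each later point $Z$, we compute $\varphi_x(Z)$ by bisection. We then find $\varphi_x(Z+s^5e_k)$ by a doubling search that starts from the prediction $\varphi_x(Z)+s^5\widetilde\nabla_k(Z_0)$. This search takes
$$O\Big(\log\big(2+d^4|\widetilde\nabla(Z)-\widetilde\nabla(Z_0)|/q\big)\Big)$$
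queries. By (6) and (13), its expected cost is $O(\log d+\rho/q)$. Integrating against $q\,d\gamma_s$ gives $O(\log d)$ per coordinate, on average. The total is $\widetilde O(dL)=\widetilde O(d^{3/2})$. ∎

## Appendix D: Proof of Proposition 3.5

*Smoothing.* Every $a$ in the polar body of $K$ satisfies $|a|/\sqrt{2\pi}=\mathbb E(a\cdot Z)_+\le w$. Hence $\|\cdot\|_K$ is $3w$-Lipschitz. Set
$$\eta=d^{-1/8},\qquad k_0=dw\eta,\qquad V(x)=2d\,(\|x\|_K-1)_+,\qquad U(x)=\mathbb EV(x+\eta Z).$$
Let $\mu\propto e^{-U}$ and $\mu_{t,y}\propto e^{-U(x)-t|x-y|^2/2}$.

On $K$ we have $U\le2k_0$. Moreover $U\ge V$, so
$$\int e^{-U}\le\operatorname{vol}(K)\int_0^\infty2d\,e^{-2ds}(1+s)^d\,ds\le2\operatorname{vol}(K).$$
Thus the uniform distribution on $K$ has relative entropy at most $3k_0$ with respect to $\mu$. The chain rule, applied to the pair $(X,X+Z)$, gives $\mathbb E\,\mathrm{KL}(\nu_Y\|\mu_{1,Y})\le3k_0$.

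Since $\mu_{1,y}$ is $1$-strongly log-concave, it satisfies Talagrand's inequality $W_2^2\le2\,\mathrm{KL}$. For two laws with covariance at most $I$, the covariances differ by at most $2W_2$ in Frobenius norm. To see this, take centered, optimally coupled $X,X'$ and apply Bessel's inequality to $\mathbb E[(X-X')X^\top]$ and $\mathbb E[X'(X-X')^\top]$. Therefore
$$\mathbb E\|A(Y)-\operatorname{Cov}(\mu_{1,Y})\|_F^2\le24k_0. \tag{15}$$

*Branching.* Put $J(t,y)=t\operatorname{Cov}(\mu_{t,y})$, so that $0\preceq J\preceq I$. Stochastic localization moves from $(t,y)$ to $(r,y_r)$, where
$$y_r=\big(ty+(r-t)X+\sqrt{r-t}\,Z\big)/r,\qquad X\sim\mu_{t,y}.$$
Along this process $\frac d{dr}\mathbb E\operatorname{Cov}(\mu_{r,y_r})=-\mathbb E[\operatorname{Cov}(\mu_{r,y_r})^2]$ (Eldan, 2013). For $t\le t_*$, integration gives
$$J(t,y)=\frac t{t_*}\,\mathbb EJ(t_*,y_{t_*})+\int_t^{t_*}\frac t{r^2}\,\mathbb E\big[J(r,y_r)^2\big]\,dr. \tag{16}$$
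We take $T=2dw/\eta$ and $t_*=T^2/k_0=4wd^{11/8}$.

Start one particle at $(1,Y)$. A particle at $(t,y)$ draws $\upsilon$ uniformly from $(0,1)$ and moves to $(r,y_r)$ with $r=\min(t_*,t/\upsilon)$. If $r<t_*$, it splits into two independent particles. Otherwise it becomes a leaf.

In the time scale $\log t$ this is a Yule process. Hence the number $n$ of leaves is geometric with mean $t_*$, and the expected number of splits in $[t,t+dt]$ is $dt$. Let $y_1,\dots,y_n$ be the leaf positions from left to right. Iterating (16) and using bounded convergence, we get, conditionally on $Y$,
$$J(1,Y)=\mathbb E\big[J(t_*,y_1)\cdots J(t_*,y_n)\big].$$

*The leaves.* For each $x$, the function $f(z)=V(x+\eta z)/(2dw\eta)$ is convex and $3$-Lipschitz with $\mathbb Ef(tZ)\le f(0)+t$. A comparison query to $f$ takes at most one membership query. Furthermore $H(x):=\nabla^2U(x)=T\,\mathbb E\nabla^2f(Z)$, so $\operatorname{tr}H\le T\le t_*$.

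The Cramér–Rao and Brascamp–Lieb inequalities give, with expectations under $\mu_{t_*,y}$,
$$I-\mathbb EH/t_*\preceq J(t_*,y)\preceq I-\mathbb EH/t_*+\mathbb E[H^2]/t_*^2.$$
Draw $X_i\sim\mu_{t_*,y_i}$ independently and put $Q_i=\prod_{l\le i}(I-H(X_l)/t_*)$. All factors are contractions. Replacing them one at a time shows that $J(1,Y)-\mathbb EQ_n$ has nuclear norm at most $\mathbb En\cdot T^2/t_*^2=k_0$. Its operator norm is at most $2$, so
$$\|J(1,Y)-\mathbb EQ_n\|_F^2\le2k_0. \tag{17}$$

Let $\widehat D_i$ be the output of Lemma 3.3 at $X_i$. Starting from $\widehat Q_0=I$, let $\widehat Q_i$ be the Frobenius projection of $\widehat Q_{i-1}(I-T\widehat D_i/t_*)$ onto the convex set of contractions.

Condition on the tree and the $X_i$, and put $e_i^2=\mathbb E\|\widehat Q_i-Q_i\|_F^2$. The projection does not increase the distance to $Q_i$. Separating bias and variance gives
$$e_i^2\le(e_{i-1}+b)^2+v,\qquad b=Cd^{-3}T/t_*,\qquad v=\widetilde O(T^2/t_*^2).$$
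By induction $e_n\le nb+\sqrt{nv}$, and therefore
$$\mathbb E\|\widehat Q_n-Q_n\|_F^2=\widetilde O(k_0). \tag{18}$$

We output the symmetric part of the average of $\widehat Q_n$ over $\widetilde O(1)$ independent trees. By the matrix Hoeffding inequality, the corresponding average of the contractions $Q_n$ is within $\alpha$ of $\mathbb EQ_n$ in operator norm, with probability $1-\beta/4$. The symmetric part of this error is $E_1$. The errors in (15), (17) and (18) form $E_2$, which is bounded by Markov's inequality.

*Cost.* By (R3) with $G=6dw$, a draw from $\mu_{t,y}$ with total variation error $N^{-C}$ costs $\widetilde O(d^2/t)$ queries. All draws in one tree thus cost $\widetilde O(d^2)$ in expectation. The leaves cost $\widetilde O(t_*d^{3/2})=\widetilde O(d^{23/8})$. Coupling with exact draws, and stopping when the cost exceeds $4/\beta$ times its expectation bound, completes the proof. ∎

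## Appendix E: Proof of Proposition 3.6

*Matrix–vector products.* Write $\xi=\zeta+\xi^\circ$, where $\zeta\sim\mathcal N(0,2\pi\ell^{-2}I)$ is the constant part. Let $\Phi(u)$ be the constant part of $\Pi(y+u+\xi^\circ)$. Like $\Pi$, the map $\Phi$ is a $1$-Lipschitz gradient field.

Put $\tilde m(u)=\mathbb E\Phi(u+\zeta)$ and $\tilde A=\nabla\tilde m(0)=\mathbb E\nabla\Phi(\zeta)$, a symmetric matrix. For $|u|\le1$ we have three estimates:

- $|\tilde m(u)-m(y+u)|\le\delta$, by Lemma 3.1(b);
- $\|\nabla\tilde m(u)-\tilde A\|\le\ell|u|$, by the total variation distance between $\zeta$ and $\zeta+u$;
- $\|A(y+u)-A(y)\|\le C|u|$, since windows have bounded third central moments in every direction.

Taking $|u|=\sqrt\delta$ gives $\|\tilde A-A(y)\|\le C\ell\sqrt\delta$. We choose $\delta$ so that this is at most $\alpha$. With $a=2\alpha$, the current estimate $M$ then satisfies
$$\Gamma:=\tilde A-M=E_1+E_2,\qquad\|E_1\|\le a,\qquad\|E_2\|_F^2\le k.$$

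Let $\tau=e^{-\log^3N}$. For $v\ne0$, let $\mathsf G(v)$ be the average of $b=\lceil a^{-2}\log^2N\rceil$ independent copies of
$$|v|\,\frac{\Phi(\zeta+\tau v/|v|)-\Phi(\zeta)}\tau-Mv,$$
and let $\mathsf G(0)=0$. One evaluation costs $\widetilde O(d^2)$ queries.

The first term has norm at most $|v|$. It is an average of $\nabla\Phi(\cdot)v$ over points whose laws are within $\ell\tau$ of the law of $\zeta$. By the vector Hoeffding inequality, we may assume that
$$|\mathsf G(v)-\Gamma v|\le a|v|$$
in all calls. Moreover, for every unit vector $e$, Jensen's inequality gives
$$\mathbb E\,\mathsf G(v)=\Gamma v,\qquad\mathbb E(e\cdot\mathsf G(v))^2\le(e\cdot\Gamma v)^2+b^{-1}\,\mathbb E(e\cdot\nabla\Phi(\zeta)v)^2, \tag{19}$$
up to errors of size $\tau N^{O(1)}|v|$ and $\tau N^{O(1)}|v|^2$. These include the numerical error from Lemma 3.1(c). Over $O(\log d)$ iterations they are amplified by at most $e^{O(\log^2N)}$, so they are absorbed by the constants below.

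*Searches.* A search draws $v_0\sim\mathcal N(0,I)$ and computes $v_{i+1}=\mathsf G(v_i)$ for $i<t=\lceil C\log d\rceil$. It succeeds if $|v_{i+1}|\ge5a|v_i|>0$ for some $i$. In that case we put $v=v_i/|v_i|$ and $u=v_{i+1}/|v_i|$, and add the symmetric part of $uv^\top$ to $M$.

Since $|E_2v-u|\le2a$ and $|u|\ge5a$,
$$\|E_2-uv^\top\|_F^2=\|E_2\|_F^2-|E_2v|^2+|E_2v-u|^2\le\|E_2\|_F^2-5a^2.$$
Symmetrizing does not increase the Frobenius norm. Hence at most $k/(5a^2)$ searches succeed.

Suppose now that $\lambda=\|\Gamma\|\ge10a$, and let $e$ be a unit eigenvector of $\Gamma$ with eigenvalue $\pm\lambda$. By (19), each iteration multiplies $\|\mathbb E[v_iv_i^\top]\|$ by at most $\lambda^2+1/b$. Therefore
$$\mathbb E(e\cdot v_t)^2\le2\lambda^{2t},\qquad\big|\mathbb E[(e\cdot v_t)(e\cdot v_0)]\big|\ge0.9\lambda^t.$$
By Hölder's inequality, the probability $p$ that $|e\cdot v_t|\ge\lambda^t/2$ satisfies $0.9\le0.5+2p^{1/4}$.

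An unsuccessful search has $|v_t|\le(\lambda/2)^t|v_0|$. This is compatible with the preceding event only if $|v_0|\ge2^{t-1}$, which has probability at most $p/2$. So a search succeeds with probability at least a positive constant.

We stop after $C\log N$ consecutive failures. With probability at least $1-\beta$ we then have $\|\Gamma\|<10a$, and thus $\|A(y)-M\|\le21\alpha$. The number of calls to $\mathsf G$ is $\widetilde O(k)$. ∎

## Appendix F: Proof of Theorem 4.1

We begin with an auxiliary estimate. For $X\sim\nu$ and $S\succ0$, let $\mathcal V(S)=\mathbb E\operatorname{Cov}(X\mid X+S^{1/2}Z)$.

**Lemma F.1.** *If $S\succeq t\Sigma$, then $\frac t{t+c_P}\Sigma\preceq\mathcal V(S)\preceq\Sigma$.*

*Proof.* The upper bound is the law of total variance. Adding noise increases $\mathcal V$, so after a linear change of coordinates we may assume $\Sigma=I$ and $S=tI$.

We use the heat-flow argument of Chen, Chewi, Salim and Wibisono (2022). For a unit vector $e$, put $Y_t=X+\sqrt tZ$, $h_t(y)=\mathbb E[e\cdot X\mid Y_t=y]$ and $v(t)=\operatorname{Var}h_t(Y_t)$. The Poincaré constant of $Y_t$ is at most $c_P+t$, so
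$$v'(t)=-\mathbb E|\nabla h_t(Y_t)|^2\le-\frac{v(t)}{c_P+t}.$$
Hence $e^\top\mathcal V(tI)e=1-v(t)\ge t/(t+c_P)$. ∎

*Proof of Theorem 4.1.* Algorithm 1 uses $\widetilde O(1)$ samples from $\nu$. By Corollary 3.2, they can be coupled with exact independent samples, except on an event of probability $1/100$.

Let $\bar x$ be the centroid of $K$. By (R4), $\mathbb E\|\Sigma^{1/2}Z\|_{K-\bar x}\le C\log d$. The average $x_0$ is log-concave with covariance $\Sigma/\lceil C\log^4d\rceil$. So (R4) and Markov's inequality give $\|x_0-\bar x\|_{K-\bar x}\le1/2$ with probability at least $99/100$. In that case $K-x_0\supseteq\frac12(K-\bar x)$, and
$$\mathbb E\|\Sigma^{1/2}Z\|_{K-x_0}\le C\log d. \tag{20}$$

We claim that, with high probability, for all $i$,
$$a_i^{-1}\Sigma\preceq\Sigma_i\preceq(1+\varepsilon)\Sigma,\qquad\text{where}\quad a_0=(d+1)^2R^2,\quad a_{i+1}=1+\varepsilon a_i/4. \tag{21}$$
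The case $i=0$ follows from $\Sigma\preceq R^2I$ and the inclusions $\mathbb B\subseteq K\subseteq\bar x+(d+1)\Sigma^{1/2}\mathbb B$ (Kannan, Lovász and Simonovits, 1995).

Suppose that (21) holds for some $i$. By (20) and Jensen's inequality,
$$\mathbb E\|Z\|_{K_i}\le C\sqrt\omega\log d=\widetilde O(1).$$
Since also $a_i\le a_0$, the body $K_i$ is admissible, and the points $y$ have norm at most $N$ with overwhelming probability.

Apply Propositions 3.5 and 3.6 with accuracy $\alpha/42$. They compute each $A(y)$ to within $\alpha/2$ using
$$\widetilde O\big(d^{23/8}+d^{7/8}\cdot d^2\big)=\widetilde O(d^{23/8})$$
queries.

The matrices $A(y)$ are independent, lie between $0$ and $I$, and have mean $W^{-1}\mathcal V(\omega\Sigma_i)W^{-1}$. By the matrix Hoeffding inequality, $\widehat A$ is within $\alpha$ of this mean. Hence
$$\mathcal V(\omega\Sigma_i)\preceq\Sigma_{i+1}\preceq\mathcal V(\omega\Sigma_i)+\tfrac\varepsilon2\Sigma_i.$$
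Lemma F.1 with $t=\omega/a_i$ now gives (21) for $i+1$.

There are $\widetilde O(1)$ calls and concentration events in total, so their failure probabilities can be chosen to sum to at most $1/20$. We stop the algorithm if it exceeds its query budget. After $C\log(dR)$ rounds we have $a_i\le1+\varepsilon$, and (21) implies (1). ∎
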